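\documentclass[10pt]{article}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\pa{\partial}
\newcommand\na{\nabla}
\newcommand\Om{\Omega}
\newcommand\Ga{\Gamma}
\newcommand\si{\sigma}
\newcommand\al{\alpha}
\newcommand\de{\delta}
\newcommand\la{\lambda}
\newcommand\ep{\varepsilon}
\newcommand\id{\mathrm{id}}
\newcommand\Cc{\mathcal C}
\newcommand\Kc{\mathcal K}
\newcommand\sB{\mathsf B}
\newcommand\sF{\mathsf F}
\newcommand\sS{\mathsf S}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Lip{Lip}
\DeclareMathOperator\dist{dist}

\title{Local wellposedness for the free boundary Euler equations\\ with corners, cusps and edges in any dimension}
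\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish local wellposedness for the free boundary incompressible Euler equations, in every dimension and with vorticity, for interfaces that may have acute corners, cusps of any order, conical points, edges and polyhedral vertices. No symmetry is needed, and the angles evolve with the flow. In the plane, the result fails for right and obtuse angles.
\end{abstract}

\tableofcontents

\section{Introduction}

Suppose that an inviscid incompressible fluid, surrounded by vacuum, occupies an open set $\Om(t)\subset\R^d$ at time $t$, where $d\ge2$. In the absence of surface tension, its velocity $v$ and pressure $p$ satisfy
\begin{subequations}\label{euler}
\begin{align}
\pa_tv+(v\cdot\na)v=-\na p-ge_d&\quad\text{in }\Om(t),\\
\na\cdot v=0&\quad\text{in }\Om(t),\\
p=0&\quad\text{on }\pa\Om(t),
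\end{align}
\end{subequations}
and $\Om(t)$ is transported by $v$. The constant $g\ge0$ is gravity. We do not assume that the flow is irrotational.

For regular interfaces, the Cauchy problem is well understood as long as the Rayleigh--Taylor coefficient $\si:=-\pa_np$ has a positive lower bound, $n$ being the outer normal. We refer to Wu \cite{Wu97,Wu99} for irrotational flows, and to Christodoulou and Lindblad \cite{CL}, Lindblad \cite{Li} and Coutand and Shkoller \cite{CS} for flows with vorticity. Ifrim, Pineau, Tataru and Taylor \cite{IPTT} have developed a complete theory for drops whose velocity and boundary are of class $H^s$, $s>\frac d2+1$.

Our subject is interfaces that are not $C^1$, the classical example being the extreme Stokes wave \cite{AFT}. At the singular points we consider, $\si$ vanishes. Kinsey and Wu \cite{KW} and Wu \cite{Wu19} constructed a wellposedness theory for planar irrotational waves with crests and cusps, and Agrawal \cite{Ag} proved that the singularities in that class are rigid: their angles cannot change. C\'ordoba, Enciso and Grubic \cite{CEG1} then proved local existence in a class where the angles do change. Their fluid is planar and irrotational, and consists of two drops that are symmetric about both axes and meet at a common tip. The tip is either an acute corner or a cusp of width $|x_1|^{1+\mu}$ with $\frac12<\mu\le1$. In \cite{CEG2} the same authors removed the symmetry and included gravity in the case of corners, still for planar irrotational flows. They also found an ODE for the corner and used it to prove finite time breakdown. A different kind of corner, formed by the free surface and a solid wall, is studied in \cite{dP,MW}.

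The three-dimensional problem was raised in \cite{CEG1}. We know of no local wellposedness theorem for free surfaces with singular points in dimension three, nor with vorticity in any dimension. The aim of this paper is to prove one that covers both, and that treats all these types of singularity at once.

There are two obstacles. The Cauchy integrals and conformal maps of the planar theory are no longer available. Moreover, an analysis based on asymptotic expansions must be redone for each type of singularity. Our starting point is that the equations are invariant under the scaling $(x,v,p)\mapsto(\ell x,\ell v,\ell^2p)$, which leaves time untouched. Let $\rho(x)$ be the length at which the interface looks regular near $x$. This is the distance to the tip for a corner, and the width of the fluid for a cusp. If $\na v=O(1)$ and $\si\approx\rho$, then on each ball of radius $\rho$ one sees a regular, nondegenerate problem of unit size. We show that the coupling among these infinitely many problems is controlled by the maximum principle alone. For this one needs a single geometric condition: the solution of $-\Delta\tau=1$ with zero boundary values must be $O(\rho^2)$.

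The main result can be summarized as follows. The precise statement is Theorem~\ref{T.main}, and the examples are verified in Proposition~\ref{P.ex}.

\begin{theorem}\label{T.intro}
For every $d\ge2$, the system \eqref{euler} is locally well posed in a scale-invariant class of weighted Sobolev spaces, under the degenerate Rayleigh--Taylor condition $\si\gtrsim\rho$. The flow need not be symmetric or irrotational. The class allows for planar corners of any opening in $(0,\frac\pi2)$, outward cusps of any order, conical points whose link has first Dirichlet eigenvalue larger than $2d$, acute edges, and simplices with acute dihedral angles, such as the regular tetrahedron.
\end{theorem}

\begin{remark}
The angles change for typical data, according to an ODE derived in Theorem~\ref{T.cone}. The bound $\frac\pi2$ is optimal: by Theorem~\ref{T.sharp}, a planar corner of opening in $[\frac\pi2,\pi)$ admits no $C^1$ solution if $\tr(\na v_0)^2>0$.
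\end{remark}

\begin{remark}
By wellposedness we mean existence without loss of derivatives, uniqueness, and continuous dependence in a weaker topology. For $d=2,3$ we need four derivatives of the interface, as in \cite{CEG1}. Our norms are scale invariant, and we neither assume nor propagate the additional decay at the tip that is built into the norms of \cite{CEG1,CEG2}. We do not treat the rigid crests of \cite{Wu19}, where $\na v$ vanishes at the tip, or the infinitely deep periodic ocean, which \cite{CEG2} also covers.
\end{remark}

Several tools are borrowed. The local energy goes back to \cite{CL,CS}, and we write it with Alinhac's good unknowns \cite{Al} in the Lagrangian form used by Gu and Wang \cite{GW}. Uniformly local spaces were applied to water waves by Alazard, Burq and Zuily \cite{ABZ}. Viewing a singular domain as a manifold of bounded geometry is familiar in elliptic theory, see \cite{AGN}. Finally, we use the theory of \cite{IPTT} for smooth drops. To do so we cut off the singular set, and then repair the Rayleigh--Taylor condition near the cut by adding short waves to the velocity.

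Section~\ref{S.prelim} introduces the Lagrangian equations and the function spaces. Section~\ref{S.dir} contains the elliptic estimates. The wellposedness theorem is stated and proved in Section~\ref{S.main}. In Section~\ref{S.ex} we discuss examples, the motion of the singular points and nonacute corners. The proof of a geometric lemma is left to the Appendix.

\section{Preliminaries}\label{S.prelim}

We fix an integer $s>\frac d2+2$. By passing to a freely falling frame, we assume from now on that $g=0$.

\subsection{Equations in Lagrangian formulation}

Let $\Om=\Om(0)$, let $X(t,\cdot)$ be the flow of $v$, and set $U=X_t$ and $q=p\circ X$. We write $D=(\na X)^{-T}\na$ for the Eulerian gradient, $(DU)_{kl}=D_lU_k$, and $\Delta_X=D\cdot D$. The Cauchy problem becomes
\begin{equation}\label{lag}
X_{tt}+Dq=0,\qquad \det\na X=1,\qquad q|_{\pa\Om}=0,\qquad (X,X_t)|_{t=0}=(\id,v_0).
\end{equation}
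Since the Jacobian is one, $D$ can be integrated by parts and $\Delta_X$ is a symmetric operator in divergence form. From $[\pa_t,D_l]=-D_lU\cdot D$ we get $D\cdot U=0$ and
\begin{gather}
\pa_tDU=-D^2q-(DU)^2,\qquad -\Delta_Xq=\tr(DU)^2,\label{DU}\\
\Delta_Xq_t=\Delta_XU\cdot Dq+4\tr(DU\,D^2q)+2\tr(DU)^3.\label{qt}
\end{gather}

\subsection{Weighted Sobolev spaces}

A \emph{weight} is a function $\rho:\R^d\to[0,\infty)$ with Lipschitz constant at most $\frac12$. We set $\Sigma=\{\rho=0\}$ and $B_x=B(x,\rho(x))$. Given an open set $\Om\subset\R^d\setminus\Sigma$, which may be unbounded or disconnected, the regular part of its boundary is $\Ga=\pa\Om\setminus\Sigma$. We use the norms
\[
\|f\|_{k,m}:=\sup_{x\in\Om}\ \sum_{l=0}^k\rho(x)^{l-m-d/2}\,\|\na^lf\|_{L^2(\Om\cap B_x)},
\]
which express that $\na^lf=O(\rho^{m-l})$ in the mean.

The \emph{torsion function} $\tau_\Om$ is the supremum, over smooth $\Om'\Subset\Om$, of the solutions of $-\Delta\tau=1$ in $\Om'$ with $\tau|_{\pa\Om'}=0$. It increases with $\Om$ and lies below every $w\ge0$ with $-\Delta w\ge1$.

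\begin{definition}
The triple $(\Om,v_0,\rho)$ is \emph{$M$-admissible} if the following conditions hold.
\begin{itemize}
\item[(A1)] For each $x\in\Ga$ there are Cartesian coordinates $y=(y',y_d)$, with origin $x$ and unit of length $\rho(x)$, in which $\Om\cap B_x=\{|y|<1,\ y_d>h(y')\}$ and $\|h\|_{H^s(|y'|<1)}\le M$.
\item[(A2)] $\tau_\Om\le M\rho^2$ in $\Om$.
\item[(A3)] $\na\cdot v_0=0$, $\Lip v_0\le M$ and $\|\na v_0\|_{s-1,0}\le M$.
\item[(A4)] $\si=-\pa_np_0\ge\rho/M$ on $\Ga$.
\end{itemize}
Here Lipschitz constants refer to the Euclidean distance, and $p_0$ is the unique solution of $-\Delta p_0=\tr(\na v_0)^2$, $p_0|_\Ga=0$, that is $O(\rho^2)$; see Lemma~\ref{L.dir}. The triple is \emph{smooth} if $\Om$ is smooth and bounded, $v_0\in C^\infty(\overline\Om)$ and $\rho>0$ on $\overline\Om$.
\end{definition}

If $\Om$ is bounded, $p_0$ is the usual pressure, continuous on $\overline\Om$ and zero on $\pa\Om$. Replacing $\rho$ by $\de\rho$ with $0<\de<1$ only changes $M$. Unless otherwise stated, the constants $c$, $C$ and those implicit in $\lesssim$ and $\approx$ depend only on $d$, $s$ and $M$.

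Assume (A1). We denote by $G_r$ either the ball $\{|z|<r\}$ or the half-ball $\{|z|<r,\ z_d\ge0\}$. In the second case $G_r^0$ is its flat part, and in the first $G_r^0=\emptyset$. For a small $\de=\de(M)$, the \emph{boundary chart} at $x\in\Ga$ is the map on the half-ball $G_4$ given in the coordinates of (A1) by
\[
z\mapsto(\de z',\,\de z_d+h(\de z')).
\]
Its \emph{size} is $\ell=\de\rho(x)$. An \emph{interior chart} of size $\ell\approx\rho(x)$ is a map $z\mapsto x+\ell z$ from the ball $G_4$ into $\Om\cap B_x$. In both cases the Jacobian is the constant $\ell^d$.

Vitali's lemma provides charts $\Phi_i$, of sizes $\ell_i$, such that the sets $\Phi_i(G_1)$ cover $\Om\cup\Ga$ and each $\Phi_i(G_4)$ meets at most $C$ of the others. We fix a $C^2$ partition of unity $\theta_i$ subordinate to $\Phi_i(G_2)$, with $|\na^k\theta_i|\lesssim\rho^{-k}$ for $k\le2$. Composition with an $H^s$ diffeomorphism preserves $H^k$ for $k\le s$ (see \cite{IKT}), so
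\begin{equation}\label{equiv}
\|f\|_{k,m}\approx\sup_i\ell_i^{-m}\|f\circ\Phi_i\|_{H^k(G_r)},\qquad 0\le k\le s,\quad 1\le r\le4.
\end{equation}
We will often use that $H^{s-2}(G_r)$ is an algebra of H\"older continuous functions. Two points of $\Om$ either lie in a common chart or satisfy $|x-y|\gtrsim\rho(x)+\rho(y)$. Hence
\begin{equation}\label{lip}
\Lip f\lesssim\sup_\Om\big(\rho^{-1}|f|+|\na f|\big).
\end{equation}

When we work \emph{in a chart} $\Phi$ of size $\ell$, we set $Y=\ell^{-1}X\circ\Phi$ and write $U$, $q$ for $\ell^{-1}U\circ\Phi$, $\ell^{-2}q\circ\Phi$. We also write $\pa$ for derivatives in $z$, and
\[
A=(\pa Y)^{-1},\qquad D_l=A^k_l\pa_k,\qquad N_l=-A^d_l,\qquad a=\pa_dq|_{G_4^0}.
\]
Then $\det\pa Y=1$ and the equations keep their form. On $G_4^0$ the vector $N$ is an outer normal, $Dq=-aN$ and $a=\si/(\ell|N|)$.

Finally, let $(\Om_j,v_j,\rho_j)$ satisfy (A1)--(A3) with a common $M$, and let $(\Om,v,\rho)$ satisfy (A1). We say that the sequence \emph{converges locally} to $(\Om,v,\rho)$ if $\rho_j\to\rho$ locally uniformly, $1_{\Om_j}\to1_\Om$ in $L^1_{\rm loc}(\R^d\setminus\Sigma)$, and $v_j\to v$ locally uniformly in $\Om$. The graphs in (A1) are precompact in $C^2$. So the first two conditions imply that $\Ga_j\to\Ga$ locally in $C^2$ away from $\Sigma$, and that each compact subset of $\Om$ is eventually contained in $\Om_j$. In particular, the limit satisfies (A2) and (A3).

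\section{The Dirichlet problem on singular domains}\label{S.dir}

In this section $(\Om,\rho)$ satisfies (A1) and (A2), and $X:\Om\to\R^d$ is a map with
\begin{equation}\label{near}
\det\na X=1,\qquad\|\na X-I\|_{s-1,0}\le\ep_0,
\end{equation}
where $\ep_0=\ep_0(M)$ is fixed in the next lemma. For local elliptic estimates we refer to \cite{GT}.

\begin{lemma}\label{L.bar}
There are $\ep_0>0$ and $w\in C^2(\Om)$ such that $w\approx\rho^2$, $|\na w|\lesssim\rho$, $|\na^2w|\lesssim1$, and $-\Delta_Xw\ge1$ whenever \eqref{near} holds.
\end{lemma}

\begin{proof}
The function $\tau=\tau_\Om$ is the increasing limit of the torsion functions of a smooth exhaustion of $\Om$. By (A2) and Caccioppoli's inequality, their extensions by zero are bounded in $H^1_{\rm loc}(\R^d\setminus\Sigma)$. Thus $-\Delta\tau=1$ and $\tau$ has zero trace on $\Ga$. The graphs in (A1) are bounded in $C^{2,\gamma}$ for some $\gamma>0$, so Schauder's estimates give $|\na\tau|\lesssim\rho$ and $|\na^2\tau|\lesssim1$.

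For small $\ep$, the function $w=3\tau+\ep\sum_i\ell_i^2\theta_i$ obeys the stated bounds and $-\Delta w\ge2$. By \eqref{near} and the Sobolev embedding,
\[
|\Delta_Xw-\Delta w|\lesssim\ep_0\big(|\na^2w|+\rho^{-1}|\na w|\big)\lesssim\ep_0.\qedhere
\]
\end{proof}

The following maximum principle is proved by the argument of Omori and Yau.

\begin{lemma}\label{L.max}
Let $q\in C^2(\Om)\cap C(\Om\cup\Ga)$ satisfy $q\le0$ on $\Ga$, $\sup q/\rho^2<\infty$ and $-\Delta_Xq\le m$, where $m\ge0$ is a constant. Then $q\le mw$.
\end{lemma}

\begin{proof}
Let $u=q/w$ and suppose that $\Lambda=\sup u>0$. Given $0<\ep<\Lambda$, choose $x\in\Om$ with $u(x)>\Lambda-\ep$. The function $u(y)-\ep|y-x|^2/\rho(x)^2$ is at most $\Lambda-\ep$ on the boundary of $\Om\cap B_x$, so it attains its maximum inside. At that point $u>\Lambda-\ep$, $|\na u|\lesssim\ep/\rho$ and $\na^2u\le C\ep\rho^{-2}I$. Therefore
\[
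m\ge-u\Delta_Xw-2Du\cdot Dw-w\Delta_Xu\ge\Lambda-C\ep.
\]
Now let $\ep\to0$.
\end{proof}

\begin{lemma}\label{L.dir}
If $\|f\|_{s-2,0}<\infty$, the problem $-\Delta_Xq=f$, $q|_\Ga=0$ has exactly one solution with $q=O(\rho^2)$. It satisfies
\[
\rho^{-2}|q|+\rho^{-1}|\na q|\lesssim\sup|f|,\qquad\|q\|_{s,2}\lesssim\|f\|_{s-2,0}.
\]
\end{lemma}

\begin{proof}
The solutions on a smooth exhaustion are bounded by $w\sup|f|$. As in Lemma~\ref{L.bar}, a subsequence converges to a solution with the same bound and zero trace on $\Ga$. In a chart the equation reads $-\pa\cdot(AA^T\pa q)=f$, with uniformly elliptic coefficients bounded in $H^{s-1}\subset C^1$. The gradient bound follows from the local $C^{1,\gamma}$ estimate.

For the last bound, note that for $1\le|\beta|\le s-1$
\[
\|[\pa^\beta,AA^T]\pa q\|_{L^2}\lesssim\|\pa(AA^T)\|_{H^{s-2}}\|\pa q\|_{H^{|\beta|-1}}.
\]
The usual induction, which estimates tangential derivatives first and recovers the others from the equation, then yields
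\[
\|q\|_{H^s(G_1)}\lesssim\|f\|_{H^{s-2}(G_4)}+\|q\|_{L^2(G_4)}.
\]
We conclude by \eqref{equiv}. Uniqueness follows from Lemma~\ref{L.max}.
\end{proof}

\begin{remark}\label{R.sigma}
If $(\Om_j,v_j,\rho_j)$ converges locally to $(\Om,v,\rho)$, then $\si_j(x_j)\to\si(x)$ whenever $\Ga_j\ni x_j\to x\in\Ga$. Indeed, Lemma~\ref{L.dir} gives $|\na^kp_j|\lesssim\rho_j^{2-k}$ for $k\le2$. So every subsequential limit of the pressures solves the limiting Dirichlet problem and equals $p$, and the gradients converge up to $\Ga$. In particular, (A4) passes to local limits.
\end{remark}

For uniqueness we will need an estimate with very weak data.

\begin{lemma}\label{L.weak}
Let $\varpi$ vanish on $\Ga$, with $\rho^{-2}|\varpi|+\rho^{-1}|\na\varpi|$ bounded. Suppose that
\[
\Big|\int_\Om D\varpi\cdot D\varphi\Big|\le m\,\ell_i^d\,\|\varphi\circ\Phi_i\|_{H^2(G_2)}
\]
for every $i$ and every $\varphi\in H^2$ that is supported in $\Phi_i(G_2)$ and vanishes on $\Ga$. Then $\|\varpi\|_{0,2}\lesssim m$.
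\end{lemma}

\begin{proof}
Fix a chart $\Phi_k$ and $\psi\in C_c^\infty(\Om\cap\Phi_k(G_1))$ with $\|\psi\circ\Phi_k\|_{L^2}=1$. Let $\zeta$ be the solution of $-\Delta_X\zeta=\psi$ given by Lemma~\ref{L.dir}. On a smooth $\Om'\Subset\Om$, the Green function of $-\Delta_X$ is positive and symmetric, and its integral in one variable is at most $w$. Passing to the limit along an exhaustion, we obtain
\[
\int_\Om|\zeta|\le\int_\Om w|\psi|\lesssim\ell_k^{d+2}.
\]
The local $H^2$ estimate and the bounded overlap of the charts now give
\[
\sum_i\ell_i^d\|\zeta\circ\Phi_i\|_{H^2(G_2)}\lesssim\sum_i\ell_i^d\Big(\|\zeta\circ\Phi_i\|_{L^1(G_4)}+\ell_i^2\|\psi\circ\Phi_i\|_{L^2(G_4)}\Big)\lesssim\ell_k^{d+2}.
\]
In particular $|\zeta|+\rho|\na\zeta|$ is integrable. So all the sums and integrals in
\[
\int\varpi\psi=\sum_i\int D(\theta_i\varpi)\cdot D\zeta=\int D\varpi\cdot D\zeta=\sum_i\int D\varpi\cdot D(\theta_i\zeta)
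\]
converge absolutely, and $|\int\varpi\psi|\lesssim m\ell_k^{d+2}$. By duality, $\|\varpi\circ\Phi_k\|_{L^2(G_1)}\lesssim m\ell_k^2$.
\end{proof}

\section{The local wellposedness theorem}\label{S.main}

We call a solution of \eqref{lag} \emph{regular} if, for some constant $K$,
\begin{equation}\label{reg}
|\na X|+|\na X_t|+\rho|\na^2X|+\rho|\na^2X_t|+\rho^{-2}|q|+\rho^{-1}|\na q|+|\na^2q|\le K.
\end{equation}

\begin{theorem}\label{T.main}
Let $d\ge2$ and let $s>\frac d2+2$ be an integer. For every $M$ there are $T,C>0$ with the following properties.
\begin{itemize}
\item[(i)] For all $M$-admissible $(\Om,v_0,\rho)$, the problem \eqref{lag} has a regular solution on $[0,T]$ such that
\begin{equation}\label{bounds}
\begin{gathered}
\|\na X_t\|_{s-1,0}+\|q\|_{s,2}+\sup_\Om\big(\rho^{-2}|q_t|+\rho^{-1}|\na q_t|\big)\le C,\\
\Lip(X(t)-\id)\le Ct\le\tfrac12.
\end{gathered}
\end{equation}
The set $\Om(t)=X(t,\Om)$ and the functions $v=X_t\circ X^{-1}$, $p=q\circ X^{-1}$ solve \eqref{euler}. For each $t$, the triple $(\Om(t),v(t),\rho^t)$ is $C$-admissible for a weight with $\rho^t\circ X\approx\rho$.
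\item[(ii)] Any regular solution on $[0,T']\subset[0,T]$ with the same data coincides with this one.
\item[(iii)] If a sequence of $M$-admissible data converges locally to $(\Om,v_0,\rho)$, then the corresponding $(X_j,\pa_tX_j,q_j)$ converge to $(X,X_t,q)$ in $C([0,T];C^2_{\rm loc}(\Om))$.
\end{itemize}
\end{theorem}

\subsection{Preliminary identities}

Both identities are stated in a chart, for a solution that satisfies \eqref{near}. We fix a cutoff $\chi(z)$ that equals $1$ for $|z|\le2$ and is supported in $|z|<3$.

\begin{lemma}\label{L.energy}
Let $\eta$ be a vector field and $\varpi$ a function that vanishes on $G_4^0$. Set
\[
V=\eta_t-(DU)\eta,\qquad Q=\varpi-\eta\cdot Dq,\qquad E=\int_{G_4}\chi^2|V|^2+\int_{G_4^0}\chi^2a\,(\eta\cdot N)^2.
\]
If $\eta$, $V$, $a$ are Lipschitz in $(t,z)$ and $Q$ is Lipschitz in $z$, then for almost every $t$
\[
\frac{dE}{dt}=2\int_{G_4}\chi^2V\cdot(V_t+DQ)+2\int_{G_4}Q\,D\cdot(\chi^2V)+\int_{G_4^0}\chi^2a_t\,(\eta\cdot N)^2.
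\]
\end{lemma}

\begin{proof}
Since $N_t=-(DU)^TN$, we have $V\cdot N=\pa_t(\eta\cdot N)$. On $G_4^0$ we also have $Q=a\,\eta\cdot N$. Hence the divergence theorem gives
\[
\int_{G_4}\chi^2V\cdot DQ+\int_{G_4}Q\,D\cdot(\chi^2V)=\frac12\int_{G_4^0}\chi^2a\,\pa_t(\eta\cdot N)^2,
\]
which is equivalent to the claim.
\end{proof}

\begin{lemma}\label{L.good}
If $|\al|=s$ and $Y$, $f$ are smooth, then
\[
\pa^\al D_lf=D_l(\pa^\al f-\pa^\al Y\cdot Df)+r_l(f),\qquad\|r_l(f)\|_{L^2(G_4)}\lesssim\|\pa f\|_{H^{s-1}(G_4)}.
\]
\end{lemma}

\begin{proof}
Apply $\pa^\al$ to $\pa_kf=\pa_kY\cdot Df$ and multiply by $A^k_l$. This gives the identity with
\[
r_l(f)=\pa^\al Y\cdot D_lDf-A^k_l\sum_{0<\beta<\al}\binom\al\beta\,\pa^\beta\pa_kY\cdot\pa^{\al-\beta}Df.
\]
In the first term, $\pa^\al Y\in L^2$ and $D^2f\in L^\infty$. In each term of the sum, $s-2$ derivatives are distributed between $\pa^2Y$ and $\pa Df$, and both belong to $H^{s-2}\subset L^\infty$. The bound follows from Moser's product inequality.
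\end{proof}

\subsection{The a priori energy estimate}

We use the following consequence of the wellposedness theorem and the higher order energy estimates stated in \cite[Section~1.3]{IPTT}.

\begin{theorem}[\cite{IPTT}]\label{T.smooth}
Let $\Om$ be smooth, bounded and connected, and let $v_0\in C^\infty(\overline\Om)$ be divergence free with $\si>0$ on $\pa\Om$. Then \eqref{euler} has a smooth solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, at least one of the following fails on $[0,T_*)$: the flow is uniformly bi-Lipschitz; $v(t)$ and $\pa\Om(t)$ are bounded in $H^s$; $\si$ has a positive lower bound.
\end{theorem}

If $\Om$ has several components, we apply this to each one and let $T_*$ be the least of the lifespans. The point of the next result is that its constants do not depend on $\min_{\overline\Om}\rho$.

\begin{proposition}\label{P.apriori}
Part {\rm(i)} of Theorem~\ref{T.main} holds for smooth $M$-admissible data.
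\end{proposition}

\begin{proof}
Let $K>M$ and suppose that $\|\na U\|_{s-1,0}\le K$ on an interval $[0,T']\subset[0,T_*)$. We write $C_K$ for constants that may depend on $K$, while $C$ is independent of $K$. We show that $\|\na U\|_{s-1,0}\le C$ on $[0,T']$, provided that $T'$ is below a threshold depending only on $K$ and $M$.

\emph{Step 1: the pressure and the lower order terms.} If $KT'\le\ep_0$, then \eqref{near} holds. By \eqref{DU} and Lemma~\ref{L.dir}, $\|q\|_{s,2}\le C_K$. As $|\Delta_XU|\le C_K/\rho$ and $|Dq|\le C_K\rho$, the right side of \eqref{qt} is bounded by $C_K$. Lemma~\ref{L.dir} then gives
\[
\rho^{-2}|q_t|+\rho^{-1}|\na q_t|\le C_K.
\]
Now work in a chart, and let $\omega=DU-(DU)^T$. By \eqref{DU}, $\omega_t=((DU)^T)^2-(DU)^2$. Together with $U_t=-Dq$, this shows that
\[
\|\omega_t\|_{H^{s-1}}+\|\pa U_t\|_{H^{s-2}}+\sup|a_t|\le C_K.
\]
Integrating in time and using (A3) and (A4), we find for small $T'$ that
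\begin{equation}\label{low}
\|\pa Y\|_{H^{s-1}}+\|\omega\|_{H^{s-1}}+\|\pa U\|_{H^{s-2}}\le C,\qquad C^{-1}\le a\le C.
\end{equation}
In particular $|DU|\le C$.

\emph{Step 2: tangential derivatives.} Let $|\al|=s$, with $\al_d=0$ in a boundary chart. We apply Lemma~\ref{L.energy} to $\eta=\pa^\al Y$ and $\varpi=\pa^\al q$. By Lemma~\ref{L.good},
\[
V_t+DQ=-r(q)-(DU)\pa^\al U-(\pa_tDU)\pa^\al Y,\qquad D\cdot V=-\sum_lr_l(U_l).
\]
These two functions, as well as $V$ and $Q$, are bounded by $C_K$ in $L^2(G_4)$. Hence $E'\le C_K(1+E)$. At $t=0$, the function $\pa^\al Y\cdot N$ is a rescaled derivative of $h$ of order $s$, so $E(0)\le C$ by (A1) and (A3). For small $T'$ we get $E\le C$, and by \eqref{low}
\begin{equation}\label{tang}
\|\pa^\al U\|_{L^2(G_2)}+\|\pa^\al Y\cdot N\|_{L^2(G_2^0)}\le C.
\end{equation}

\emph{Step 3: normal derivatives.} We have $D_lU=-N_l\pa_dU+\sum_{k<d}A^k_l\pa_kU$ and $|N|\approx1$. Modulo tangential derivatives, the equation $D\cdot U=0$ therefore determines $N\cdot\pa_dU$, and $\omega$ determines $N\wedge\pa_dU$. Thus
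\[
\pa_dU=b_0\,\omega+\sum_{k<d}b_k\,\pa_kU,
\]
where the linear maps $b_0,\dots,b_{d-1}$ are smooth functions of $A$ and are bounded by $C$ in $H^{s-1}$. For $|\beta|=s-1$, \eqref{low} yields
\[
\|\pa^\beta\pa_dU\|_{L^2(G_2)}\le C+C\sum_{k<d}\|\pa^\beta\pa_kU\|_{L^2(G_2)}.
\]
Starting from \eqref{tang}, an induction on the number of normal derivatives gives $\|\pa U\|_{H^{s-1}(G_2)}\le C$. By \eqref{equiv}, $\|\na U\|_{s-1,0}\le C$.

We now fix $K$ larger than this constant. By continuity in time, there is $T=T(M)$ such that all the above bounds hold on $[0,T]\cap[0,T_*)$.

\emph{Step 4: the interface.} Since $|U_t|\lesssim\rho$ and $|\na U_t|\lesssim1$, \eqref{lip} gives $\Lip(U-v_0)\lesssim t$. Hence $\Lip(X-\id)\le Ct\le\frac12$, after decreasing $T$. By Kirszbraun's theorem, $X(t)$ extends to a bi-Lipschitz homeomorphism of $\R^d$. We take $\rho^t=\de'\rho\circ X(t)^{-1}$ with $\de'$ small. At time $t$, (A2) holds because $\tau_{\Om(t)}\le w\circ X^{-1}$, and (A3) and (A4) follow from the bounds already proved.

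To check (A1), take a boundary chart at $x\in\Ga$ and rotate so that $Y=(Y',Y_d)$ has $\pa_{z'}Y'=I$ at $t=0$. The trace of $\pa Y$ on $G_2^0$ is bounded in $H^{s-3/2}$, and $\pa_{z'}Y'$ stays close to $I$. So $Y(G_2^0)$ is the graph of a function $\tilde h$, and $Z=(\na\tilde h)\circ Y'$ is bounded in $H^{s-3/2}$. Apply a tangential derivative $\pa^\beta$ of order $s-1$ to the identity $\pa_kY_d=Z\cdot\pa_kY'$, $k<d$. We get
\[
\pa^\beta Z\cdot\pa_kY'=(-Z,1)\cdot\pa^\beta\pa_kY-\sum_{0<\gamma<\beta}\binom\beta\gamma\,\pa^\gamma Z\cdot\pa^{\beta-\gamma}\pa_kY'.
\]
The first term on the right is bounded in $L^2(G_2^0)$ by \eqref{tang}, since $(-Z,1)$ is parallel to $N$. So is the sum, since $\pa Z$ and $\pa^2Y$ are bounded in $H^{s-3}\cap L^\infty(G_2^0)$. Hence $\na\tilde h$ is bounded in $H^{s-1}$. As $X$ is bi-Lipschitz, the part of $\Om(t)$ within distance $\de'\rho(x)$ of $X(t,x)$ comes from this chart alone. This proves (A1).

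Finally, $\rho$ has a positive minimum on $\overline\Om$. The three conditions of Theorem~\ref{T.smooth} therefore hold on $[0,T]\cap[0,T_*)$, so $T_*>T$.
\end{proof}

\subsection{Regularization of the initial data}

We first remove the singular set. The following lemma is proved in the Appendix.

\begin{lemma}\label{L.cut}
Let $(\Om,\rho)$ satisfy {\rm(A1)}. There are smooth open sets $\Om_j\Subset\Om$ with $1_{\Om_j}\to1_\Om$ pointwise, such that $(\Om_j,\de_1\rho)$ satisfies {\rm(A1)} with a constant $M_1$. Here $\de_1$ and $M_1$ depend only on $M$.
\end{lemma}

In the presence of vorticity $\tr(\na v_0)^2$ has no sign, so the Rayleigh--Taylor condition may fail on the new part of the boundary. The next lemma repairs it. We write $\si[v]$ for the coefficient associated with a velocity $v$.

\begin{lemma}\label{L.boost}
Let $(\Om,v,\rho)$ be smooth and satisfy {\rm(A1)--(A3)}. Let $S\subset\Ga$ and $L\ge1$. There is a divergence free $u\in C^\infty(\overline\Om)$, supported in $\bigcup_{x\in S}B_x$, such that $\|u\|_{s,1}\le C(M,L)$ and
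\[
\si[v+u]\ge\si[v]-\rho/L\quad\text{on }\Ga,\qquad\si[v+u]\ge\si[v]+L\rho\quad\text{on }S.
\]
\end{lemma}

\begin{proof}
Choose $x_i\in S$ such that the balls $B(x_i,\rho(x_i)/2)$ cover $S$ and the balls $B_{x_i}$ split into $m\lesssim1$ families of disjoint balls. Consider one ball of the first family, in the coordinates of (A1). Take cutoffs $b,\tilde b\in C_c^\infty(|y|<1)$ with values in $[0,1]$, such that $b=1$ for $|y|\le\frac12$ and $\tilde b=1$ on the support of $b$.

For a large parameter $\la$, let $h_\la$ be a mollification of $h$ at length $\la^{-2}$. On the support of $\tilde b$ we have $|h-h_\la|\lesssim\la^{-2}$ and $\|h_\la\|_{C^2}\lesssim1$. Set $\xi=y_d-h(y')$ and
\[
\Theta=h_\la(y')-y_d+\mathrm iy_1,\qquad\psi=\Lambda\la^{-3/2}\,b\operatorname{Re}e^{\la\Theta},\qquad u=(\pa_d\psi)e_1-(\pa_1\psi)e_d.
\]
Until $\la$ is chosen, constants may depend on the amplitude $\Lambda$ but not on $\la$. In $\Om$,
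\[
\na^2\psi=\Lambda\la^{1/2}b\operatorname{Re}\big(e^{\la\Theta}\,\na\Theta\otimes\na\Theta\big)+O(\la^{-1/2}\tilde b\,e^{-\la\xi}).
\]
For $\mu\in\mathbb C$ and $k\in\mathbb C^2$ one has $\det\operatorname{Re}(\mu\,k\otimes k)=-|\mu|^2(\operatorname{Re}k\wedge\operatorname{Im}k)^2$. For $k=(\pa_1\Theta,\pa_d\Theta)$ the last factor equals $1$. Since $\tr(\na u)^2=2(\psi_{1d}^2-\psi_{11}\psi_{dd})$, it follows that
\[
f:=\tr(\na v+\na u)^2-\tr(\na v)^2=2\Lambda^2\la\,b^2e^{-2\la\xi}+O(\la^{1/2}\tilde b\,e^{-\la\xi}).
\]
Fix $\kappa=\kappa(M)>0$ with $\kappa|\na\xi|^2\le1$, and define
\[
P=\kappa\Lambda^2b^2\,\frac{1-e^{-2\la\xi}}{2\la}-C_1\la^{-3/2}\,\tilde b\,(1-e^{-\la\xi}).
\]
This function vanishes on $\Ga$. Using $|\na\xi|\ge1$ and $\|\xi\|_{C^2}\lesssim1$, we find
\[
-\Delta P\le2\Lambda^2\la\,b^2e^{-2\la\xi}+(C-C_1\la^{1/2})\,\tilde b\,e^{-\la\xi}+C(1+C_1)\la^{-1/2}.
\]
If $C_1$ is large, independently of $\la$, then $-\Delta P\le f+C_2\la^{-1/2}$.

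Return to the original variables, multiplying $u$ by $\rho(x_i)$ and $P$ by $\rho(x_i)^2$, and sum over the family. The function
\[
p[v+u]-p[v]-P+C_2\la^{-1/2}\tau_\Om
\]
is superharmonic and vanishes on $\Ga$. Hence it is nonnegative, and so is its inner normal derivative. As $|\na\tau_\Om|\lesssim\rho$, we obtain
\[
\si[v+u]-\si[v]\ge\kappa\Lambda^2\sum_i\rho(x_i)\,b_i^2-C\la^{-1/2}\rho.
\]
Choose $\Lambda$ with $\kappa\Lambda^2=4L$, and then $\la$ with $C\la^{-1/2}\le1/(mL)$. Both depend only on $M$ and $L$, so $\|u\|_{s,1}\le C(M,L)$. By \eqref{lip}, $v+u$ satisfies (A3) with a constant $C(M,L)$. We can thus repeat the construction for the next family, with $v+u$ in place of $v$. After $m$ steps the lemma follows.
\end{proof}

\subsection{Existence of solutions}

\begin{proof}[Proof of Theorem~\ref{T.main}\,{\rm(i)}]
Take the sets $\Om_j$ of Lemma~\ref{L.cut} and replace $\rho$ by $\de_1\rho$. Let $v_j$ be the convolution of $v_0$ with a mollifier whose radius tends to zero and is much smaller than $\dist(\Om_j,\pa\Om)$ and $\min_{\overline{\Om_j}}\rho$. Since $\tau_{\Om_j}\le\tau_\Om$, the smooth triples $(\Om_j,v_j,\rho)$ satisfy (A1)--(A3) uniformly. They converge locally to $(\Om,v_0,\rho)$.

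By Lemma~\ref{L.dir}, $\si[v_j]\ge-C\rho$. By Remark~\ref{R.sigma}, the sets
\[
S_j=\{x\in\pa\Om_j:\ \si[v_j]<\rho/(2M)\}
\]
eventually avoid any given compact subset of $\R^d\setminus\Sigma$. So do the sets $\bigcup_{x\in S_j}B_x$. Apply Lemma~\ref{L.boost} to $S_j$ with a large $L=L(M)$. We obtain smooth triples $(\Om_j,v_j+u_j,\rho)$ that are $M_2$-admissible, with $M_2=M_2(M)$, and still converge locally to $(\Om,v_0,\rho)$.

Proposition~\ref{P.apriori} provides solutions $(X_j,q_j)$ on a common interval $[0,T]$ that satisfy \eqref{bounds} uniformly. On compact subsets of $\Om$, the functions $X_j$, $\pa_tX_j$ and $q_j$ are bounded in $H^s$ and uniformly Lipschitz in time. A subsequence therefore converges in $C([0,T];C^2_{\rm loc}(\Om))$. The limit satisfies the equations and the initial conditions. It satisfies \eqref{bounds} by lower semicontinuity, and hence also \eqref{reg}. The boundary condition follows from $|q_j|\lesssim\rho\dist(\cdot,\pa\Om_j)$.

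Fix $t$. The maps $X_j(t)$ are uniformly bi-Lipschitz, so $\Om_j(t)\to\Om(t)$. Along a further subsequence, the weights $\rho_j^t$ converge to a weight $\rho^t$ with $\rho^t\circ X\approx\rho$. Condition (A1) passes to the limit by weak compactness of the graphs in $H^s$. Conditions (A2)--(A4) then pass to the local limit too.
\end{proof}

We decrease $T$, if necessary, so that this solution satisfies \eqref{near}.

\subsection{Uniqueness and continuous dependence}

\begin{proposition}\label{P.diff}
Let $(X,q)$ be the solution just constructed. Let $(\tilde X,\tilde q)$ be a solution on $[0,T']\times\Om$, $T'\le T$, that satisfies \eqref{reg}, and suppose that its initial velocity obeys $|\tilde v_0-v_0|\le K\rho$. Then
\[
\|\tilde X-X\|_{0,1}+\|\tilde X_t-X_t\|_{0,1}+\|\tilde q-q\|_{0,2}\le C(M,K)\,\|\tilde v_0-v_0\|_{0,1}.
\]
\end{proposition}

\begin{proof}
In this proof constants may depend on $K$. Let $\eta=\tilde X-X$, $u=\eta_t$ and $\varpi=\tilde q-q$. Both accelerations are $O(\rho)$, so $|\eta|+|u|\lesssim\rho$. Thus in every chart the rescaled functions $\eta$, $u$, $\varpi$ are bounded in $W^{2,\infty}(G_4)$. Define $V$, $Q$ and $E=E_i$ in the chart $\Phi_i$ as in Lemma~\ref{L.energy}, and set
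\[
e(t)^2=\sup_i\big(E_i+\|\eta\|^2_{L^2(G_2)}\big)<\infty.
\]
By part (i), $a\approx1$ and $|a_t|\lesssim1$. Using \eqref{equiv}, we have in every chart
\begin{equation}\label{econtrol}
\|\eta\|_{L^2(G_4)}+\|u\|_{L^2(G_4)}+\|\eta\cdot N\|_{L^2(G_2^0)}\lesssim e.
\end{equation}
All quadratic errors will be bounded by
\[
R=|D\eta|^2+|Du|^2+|D\eta||D\varpi|.
\]
The Gagliardo--Nirenberg inequality $\|\pa f\|_{L^4}^2\lesssim\|f\|_{L^2}\|f\|_{W^{2,\infty}}$ gives
\begin{equation}\label{R}
\|R\|_{L^2(G_4)}\lesssim e+e^{1/2}\|\varpi\|_{0,2}^{1/2}.
\end{equation}

We begin with the pressure. The matrix $J=(I+D\eta)^{-1}$ is bounded and equals $I-D\eta+O(|D\eta|^2)$. For the second solution, the Eulerian gradient is $J^TD$ and the velocity gradient is $(DU+Du)J$. Let $\varphi\in H^2$ be supported in $G_2$ and vanish on $G_2^0$. Subtracting the weak forms of the two pressure equations, we get
\begin{align*}
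\int D\varpi\cdot D\varphi={}&\int\big(D\eta+(D\eta)^T\big)Dq\cdot D\varphi+2\int\varphi\tr\big(DU\,Du-(DU)^2D\eta\big)\\
&+O\Big(\int R\,(|\varphi|+|D\varphi|)\Big).
\end{align*}
In the first two integrals on the right we integrate by parts to remove the derivatives from $\eta$ and $u$. Recall that $D^2q$ and $D^2U$ are bounded. The only boundary term is
\[
\int_{G_2^0}(\eta\cdot D\varphi)(N\cdot Dq)+(\eta\cdot Dq)(N\cdot D\varphi).
\]
It involves $\eta$ only through $\eta\cdot N$, because $Dq$ and $D\varphi$ are parallel to $N$ there. By \eqref{econtrol}, \eqref{R} and the trace theorem,
\[
\Big|\int D\varpi\cdot D\varphi\Big|\lesssim\big(e+e^{1/2}\|\varpi\|_{0,2}^{1/2}\big)\|\varphi\|_{H^2}.
\]
As $\|\varpi\|_{0,2}$ is finite, Lemma~\ref{L.weak} gives $\|\varpi\|_{0,2}\lesssim e$. Consequently $R$ and $Q$ are $O(e)$ in $L^2(G_4)$.

Next, the difference of the momentum equations is $u_t+(D\eta)^T\tilde X_{tt}+D\varpi=0$. It implies $|u_t|\lesssim|D\eta|+|D\varpi|$. Substituting $\tilde X_{tt}=u_t-Dq$, it becomes
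\[
u_t+DQ=-(D^2q)\eta-(D\eta)^Tu_t.
\]
In view of \eqref{DU}, this shows that $|V_t+DQ|\lesssim|\eta|+|u|+R$. Moreover, $\tr((DU+Du)J)=0$ and $\tr DU=0$ give
\[
D\cdot V=\tr(Du-DU\,D\eta)=O(R).
\]
Lemma~\ref{L.energy} now yields $E_i'\lesssim e^2$, uniformly in $i$. Therefore $e(t)^2\lesssim e(0)^2+\int_0^te^2$. Since $e(0)\lesssim\|\tilde v_0-v_0\|_{0,1}$, Gr\"onwall's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.main}\,{\rm(ii)} and {\rm(iii)}]
Part (ii) is the case $\tilde v_0=v_0$ of the proposition. In (iii), the solutions satisfy \eqref{bounds} uniformly. By the compactness argument used for (i), every subsequence has a further subsequence that converges to a regular solution with data $(\Om,v_0,\rho)$. By (ii), that solution is $(X,q)$.
\end{proof}

\section{Corners, cusps and edges}\label{S.ex}

\subsection{Examples of admissible data}

It suffices to define the weight on $\overline\Om$, since it can then be extended by $\inf_{y\in\overline\Om}(\rho(y)+\frac12|x-y|)$. In this subsection $\de$ is a small number and constants depend on the domain.

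\begin{proposition}\label{P.ex}
Let $\Om$ be bounded, and smooth except for finitely many disjoint singularities of the following types.
\begin{itemize}
\item[(a)] \emph{Conical points.} Near $x_*$, the set $\Om$ is the image of a cone under a smooth diffeomorphism whose differential at the vertex is the identity. The link of the cone is a smooth domain of $\mathbb S^{d-1}$ with first Dirichlet eigenvalue $\la_1>2d$. We take $\rho=\de|x-x_*|$.
\item[(b)] \emph{Cusps.} Near the tip, in suitable Cartesian coordinates,
\[
\Om=\{x_d>0,\ |x'-\gamma(x_d)|<\kappa(x_d)\}.
\]
The functions $\gamma$ and $\kappa>0$ are smooth for $x_d>0$ and vanish at $0$. The quantity $\kappa^{k-1}(|\kappa^{(k)}|+|\gamma^{(k)}|)$ is bounded for $1\le k\le s$, and tends to $0$ at the tip for $k=1,2$. We take $\rho=\de\kappa(x_d)$.
\item[(c)] \emph{Edges.} Near a closed submanifold of codimension two, $\Om=\{\phi_1>0,\ \phi_2>0\}$ with $\phi_1,\phi_2$ smooth. On the submanifold, $\phi_1=\phi_2=0$, $|\na\phi_1|=|\na\phi_2|=1$, and the dihedral angle lies in $(0,\frac\pi2)$. We take $\rho$ to be $\de$ times the distance to the edge.
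\end{itemize}
Then {\rm(A1)} and {\rm(A2)} hold, with $\rho$ positive away from the singularities. They also hold for a simplex with acute dihedral angles, with $\Sigma$ its $(d-2)$-skeleton and $\rho=\de\dist(\cdot,\Sigma)$.

If $\Om$ is also connected and $v_0$ satisfies {\rm(A3)}, then {\rm(A4)} holds whenever $\tr(\na v_0)^2$ is nonnegative in $\Om$ and bounded below by a positive constant near $\Sigma\ne\emptyset$.
\end{proposition}

\begin{proof}
Condition (A1) follows by rescaling. As $\tau_\Om$ is bounded, the maximum principle reduces (A2) to finding, near each singularity, a function $w_0\approx\rho^2$ with $-\Delta w_0\gtrsim1$.

In case (a), let $\phi>0$ be the first eigenfunction of a slightly larger link, with eigenvalue $\la>2d$. In polar coordinates take $w_0=r^2\phi$, so that $-\Delta w_0=(\la-2d)\phi$. In case (b) take $w_0=2\kappa^2-|x'-\gamma|^2$, so that $-\Delta w_0=2(d-1)+o(1)$. In case (c) take $w_0=\phi_1\phi_2+\ep(\phi_1^2+\phi_2^2)$. At a point of the edge with dihedral angle $2\nu$, this gives $-\Delta w_0=2\cos2\nu-4\ep$.

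For a simplex, let $l_k$ be the distances to the hyperplanes that contain the facets. For $k\ne m$, the number $-\Delta(l_kl_m)$ is twice the cosine of a dihedral angle. Hence $\tau_\Om\lesssim\min_{k\ne m}l_kl_m\le\dist(\cdot,\Sigma)^2$.

Under the last hypothesis, $p_0>0$ in $\Om$. At a point of $\Ga$ near $\Sigma$, we compare $p_0$ with the torsion function of an interior tangent ball of radius $\approx\rho$, and obtain $\si\gtrsim\rho$. On the rest of $\Ga$ we use Hopf's lemma and compactness.
\end{proof}

In the plane, (a) means that the opening is less than $\frac\pi2$. For a circular cone, it means that the half-angle is less than $\arctan\sqrt{d-1}$. Case (b) includes $\kappa=x_d^{1+\mu}$ for every $\mu>0$, and also $\kappa=e^{-1/x_d}$. The same barriers apply to the two touching drops of \cite{CEG1}, for which (A4) is the Rayleigh--Taylor condition imposed there.

On any of these domains one may take $v_0(x)=\sB x$, with $\tr\sB=0$ and $\tr\sB^2>0$, plus a smooth divergence free field of small gradient. This gives admissible data with nonconstant vorticity.

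\subsection{Evolution of the singular points}

Let $x_*\in\Sigma\cap\pa\Om$. For $r>0$, the \emph{blowup} of the data at $x_*$ is the $M$-admissible triple
\[
\frac{\Om-x_*}r,\qquad\frac{v_0(x_*+ry)-v_0(x_*)}r,\qquad\frac{\rho(x_*+ry)}r.
\]
In the examples above other than cusps, the blowups converge locally as $r\to0$ if $v_0$ is differentiable at $x_*$.

\begin{theorem}\label{T.cone}
The solution of Theorem~\ref{T.main} has the following properties on $[0,T]$.
\begin{itemize}
\item[(i)] $X(t,x_*)=x_*+tv_0(x_*)$ for all $x_*\in\Sigma\cap\pa\Om$.
\item[(ii)] Suppose that the blowups at $x_*$ converge locally to $(\Cc,\sB y,\rho_*)$, where $\Cc$ is a cone and $\sB$ a matrix. Then $r^{-1}(X(t,x_*+ry)-X(t,x_*))$ converges, locally uniformly in $\Cc$, to the flow $X^\Cc(t,y)$ with these limiting data.
\item[(iii)] Suppose also that $\Cc$ is a component of $\{y\cdot\sS y>0\}$, where $\sS$ is symmetric and $|\sS y|=O(\rho_*)$ on $\Cc$. Then $X^\Cc(t,y)=\sF(t)y$, where
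\begin{equation}\label{ode}
\sF''=\frac{\tr(\sF'\sF^{-1})^2}{\tr(\sF^{-T}\sS\sF^{-1})}\,\sF^{-T}\sS,\qquad\sF(0)=I,\quad\sF'(0)=\sB.
\end{equation}
\end{itemize}
\end{theorem}

Part (iii) applies to planar corners, to edges and to elliptic cones, and the tangent cone at time $t$ is then $\sF(t)\Cc$. Affine flows bounded by quadrics go back to Dirichlet and Longuet-Higgins; see \cite{LH,LP}.

\begin{proof}
Part (i) follows from $|X_{tt}|\lesssim\rho$. By (i), Galilean invariance and scaling, the rescaled flow in (ii) is the solution whose data are the blowup. The limiting data are admissible by Remark~\ref{R.sigma}, so (ii) follows from Theorem~\ref{T.main}\,(iii).

For (iii), note that $y\cdot\sS y$ is positive in $\Cc$, vanishes on $\pa\Cc$ and is $O(\rho_*^2)$. Lemma~\ref{L.max} then forces $\tr\sS<0$, so \eqref{ode} has a local solution. Denote the scalar quotient in \eqref{ode} by $-\la(t)$. The equation gives $\frac d{dt}\tr(\sF'\sF^{-1})=0$, so $\det\sF=1$. Hence $(\sF y,\frac12\la\,y\cdot\sS y)$ is a regular solution, and $\sF y=X^\Cc$ by uniqueness for as long as $\sF$ exists in $[0,T]$.

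It follows that $\sF$, $\sF^{-1}$ and $\sF'$ stay bounded. Moreover, Lemma~\ref{L.max} applied to $y\cdot\sS y$ with $X=X^\Cc(t)$ shows that $-\tr(\sF^{-T}\sS\sF^{-1})$ stays bounded below by a positive constant. So $\sF$ exists on all of $[0,T]$.
\end{proof}

\begin{remark}
Consider a planar corner whose sides have directions $\nu_-<\nu_+$ and whose opening is $2\nu=\nu_+-\nu_-$. In complex notation, write $\sF'\sF^{-1}z=b\bar z+\frac{\mathrm i}2\omega z$. The pressure of the affine flow is
\[
p=\frac12\Big(|b|^2-\frac{\omega^2}4\Big)\bigg(\frac{\operatorname{Re}(z^2e^{-\mathrm i(\nu_++\nu_-)})}{\cos2\nu}-|z|^2\bigg).
\]
Inserting this in the Euler equations, we find that the vorticity $\omega$ at the tip is constant and
\[
b'=-\Big(|b|^2-\frac{\omega^2}4\Big)\frac{e^{\mathrm i(\nu_++\nu_-)}}{\cos2\nu},\qquad\nu_\pm'=\frac\omega2+\operatorname{Im}\big(be^{-2\mathrm i\nu_\pm}\big).
\]
For $\omega=0$ this is the system of \cite{CEG2} in different notation. In particular
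\[
\nu'=-\sin2\nu\,\operatorname{Re}\big(be^{-\mathrm i(\nu_++\nu_-)}\big),
\]
so the opening changes whenever the flow stretches or compresses the bisector.
\end{remark}

\subsection{Right and obtuse corners}

The next result shows that acute angles are not an artifact of our function spaces.

\begin{theorem}\label{T.sharp}
Let $\Om\subset\R^2$ be a bounded Lipschitz domain with piecewise $C^1$ boundary and a corner of opening in $[\frac\pi2,\pi)$. Let $v_0\in C^1(\overline\Om)$ be divergence free, with $\tr(\na v_0)^2>0$ on $\overline\Om$. Then there is no $T>0$ for which \eqref{lag} has a solution with $X\in C^1([0,T];C^1(\overline\Om))$ and $p(t)\in H^1_0(\Om(t))$.
\end{theorem}

\begin{proof}
Suppose that there is one, and let constants depend on it. Place the corner at the origin, and let $e$ be its unit inner bisector. After decreasing $T$, we have $\Lip(X-\id)\le Ct$ and $c\le-\Delta p\le C$. In particular $p\ge0$. We use polar coordinates $(r,\vartheta)$ centered at $X(t,0)$, with $\vartheta$ measured from $e$.

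For small $T$, the part of $\Om(t)$ in a fixed disk lies in a fixed sector $|\vartheta|\le\vartheta_0<\frac\pi2$. Choose $1<\gamma<\gamma'<\min\{2,\pi/(2\vartheta_0)\}$. Comparison with $r^\gamma\cos\gamma'\vartheta$ gives $p\lesssim r^\gamma$. The interior gradient estimate then yields $|X_{tt}(t,\ep e)|\lesssim\ep^{\gamma-1}$. Hence $X_t(t,0)$ is constant, and by a Galilean transformation we may assume that it is zero. Then $X_t=O(|y|)$.

We now integrate in time Weber's identity
\[
\pa_t\big((\na X)^TX_t\big)=\na\big(\tfrac12|X_t|^2-q\big).
\]
It gives $\na\int_0^Tq\,dt=O(|y|)$, and therefore
\begin{equation}\label{weber}
\int_0^Tq(t,\ep e)\,dt=O(\ep^2).
\end{equation}

On the other hand, for each $t>0$ the set $\Om(t)$ contains a sector $\{|\vartheta|<\nu,\ r<r_0(t)\}$ with $2\nu=\frac\pi2-C_0t$. The function
\[
\frac{c\,r^2}4\Big(\frac{\cos2\vartheta}{\cos2\nu}-1\Big)-\Lambda\,r^{\pi/(2\nu)}\cos\frac{\pi\vartheta}{2\nu}
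\]
has Laplacian $-c$ and vanishes on the sides of this sector. It is nonpositive on the arc $r=r_0(t)$ if $\Lambda=\Lambda(t)$ is large, so it lies below $p$. The point $X(t,\ep e)$ has $r\approx\ep$ and $|\vartheta|\lesssim t$. Since $\pi/(2\nu)>2$ and $\cos2\nu=\sin C_0t$, we conclude that
\[
\liminf_{\ep\to0}\ep^{-2}q(t,\ep e)\gtrsim\frac1t
\]
for small $t>0$. By Fatou's lemma, this contradicts \eqref{weber}.
\end{proof}

\appendix
\section{Cutting off the singular set}

Lemma~\ref{L.cut} is akin to the chopping theorem of Cheeger and Gromov \cite{CG}. We obtain transversality one family of balls at a time, as Donaldson does in \cite{Do}.

\begin{proof}[Proof of Lemma~\ref{L.cut}]
Cover $O=\R^d\setminus\Sigma$ by balls $B_i=B(x_i,r_i)$, with $r_i=\de\rho(x_i)$ and $\de$ small, such that the doubles $2B_i$ split into a bounded number of families of disjoint balls. Let $\chi_i\ge0$ be standard cutoffs, equal to $1$ on $B_i$ and supported in $2B_i$.

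We say that $F:O\to\R$ is \emph{nondegenerate} if its rescalings $F(x_i+r_iz)$ are uniformly bounded in $H^{s+1/2}(|z|<2)$ and
\begin{equation}\label{nondeg}
|F|+\rho|\na F|\ge\gamma
\end{equation}
for some $\gamma>0$. In that case $\{F>0\}$ satisfies (A1) for a weight $\de_1\rho$, with $\de_1$ and the constant depending only on these bounds. To see this, invert the map $y\mapsto(y',F(y))$ near a zero of $F$, with $e_d$ along $\na F$. The inverse is bounded in $H^{s+1/2}$ (see \cite{IKT}), so its trace on $\{y_d=0\}$ is bounded in $H^s$.

\emph{Step 1: a defining function.} Suppose that $2B_i$ meets $\Ga$, and use the coordinates of (A1) at a point of the intersection. Extend $h$ to $H\in H^{s+1/2}(\R^d)$ with $H(y',0)=h(y')$. After a dilation in $y_d$, we may assume $|\pa_dH|\le\frac12$. Let $\phi_i$ be the last component of the inverse of $y\mapsto(y',y_d+H(y))$. On $2B_i$ it has the sign of $y_d-h(y')$, and $|\phi_i|\approx\dist(\cdot,\Ga)/\rho$. If $2B_i$ misses $\Ga$, let $\phi_i=1$ when $2B_i\subset\Om$ and $\phi_i=-1$ otherwise.

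Set $\phi=\sum_i\chi_i\phi_i$. At each point all the terms have the same sign, and on $\Ga$ their gradients all point along $-n$. So $\phi$ is nondegenerate and $\Om=\{\phi>0\}$.

\emph{Step 2: cutting.} Fix a compact set $\Kc\subset O$. Let $I_0$ be the finite set of indices $i$ for which $2B_i$ meets $\Kc$. Let $I_1$ be the finite set of those for which $2B_i$ meets $\bigcup_{k\in I_0}2B_k$. Define
\[
F=\phi-(1+\sup|\phi|)\sum_{i\notin I_1}\chi_i.
\]
Then $F\le\phi$, $F=\phi$ on $\Kc$, and $F\le-1$ outside a compact subset of $O$. Moreover, \eqref{nondeg} holds on $B_i$ for $i\in I_0$. We now extend \eqref{nondeg} to the remaining balls, one family at a time, while preserving these properties.

Let $\gamma$ be the constant achieved so far. Let $B_i$, $i\notin I_0$, belong to the next family, and use the variable $z=(x-x_i)/r_i$. We replace $F$ by $F-\chi_i\,(b_0+b\cdot z)$, where
\[
\gamma_1<b_0<2\gamma_1,\qquad|b|<\gamma_1/2,\qquad\gamma_1=c\gamma.
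\]
This decreases $F$. If $c$ is small, it changes the left side of \eqref{nondeg} by at most $\gamma/2$.

Since $F$ is bounded in $C^2$, the map $z\mapsto(F-z\cdot\na_zF,\ \na_zF)$ is Lipschitz from the unit ball of $\R^d$ to $\R^{d+1}$. So the $\gamma_2$-neighborhood of its image has measure $O(\gamma_2)$. For $\gamma_2=c\gamma_1^{d+1}$, we can choose $(b_0,b)$ outside this neighborhood. Then
\[
|F-b_0-b\cdot z|+|\na_zF-b|\ge\gamma_2/2\qquad\text{for }|z|\le1.
\]
After a bounded number of steps, $F$ is nondegenerate with constants independent of $\Kc$.

\emph{Step 3: smoothing.} For small $\ep>0$, mollify $F-\ep$ near the compact set $\{F\ge-\frac12\}$, at such a small length that the result $F_\ep$ is still uniformly nondegenerate and $|F_\ep-F+\ep|<\ep/2$. The set $\{F_\ep>0\}$ is smooth, has compact closure in $\Om$, and contains $\Kc\cap\{\phi>2\ep\}$. Letting $\Kc$ exhaust $O$ and $\ep\to0$, we obtain the sets $\Om_j$.
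\end{proof}

\end{document}
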